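\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
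\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Pila--Wilkie theorem in $P$-minimal and NIP fields]{The Pila--Wilkie theorem in $P$-minimal fields and in NIP expansions of $\RR$ and $\QQ_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Pila--Wilkie counting theorem for all sets definable in a $P$-minimal expansion of a finite extension of $\QQ_p$, in any dimension, uniformly in families, and with no assumption on Skolem functions. Over $\RR$ and $\QQ_p$ minimality turns out to be unnecessary: the theorem holds for the locally closed sets definable in any expansion of the field without the independence property. This contains the o-minimal theorem. The proof uses no parametrization or preparation theorem. It rests on a covering theorem, obtained from the structure of Hausdorff limits by induction on scales.
\end{abstract}

\maketitle

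Pila and Wilkie \cite{PW} proved that a set definable in an o-minimal expansion of the real field has few rational points outside its semialgebraic pieces. Most diophantine applications of o-minimality go through this theorem. Haskell and Macpherson \cite{HM} introduced $P$-minimality as the $p$-adic counterpart of o-minimality, but as far as we know no counting theorem has been published for general $P$-minimal structures, even for curves. We prove one in all dimensions.

Let $K$ be $\RR$ or a finite extension of $\QQ_p$, and let $X\subseteq K^n$. The \emph{algebraic part} $X^{\alg}$ consists of the points which are non-isolated in some semialgebraic subset of $X$. For $K=\RR$ this agrees with the definition in \cite{PW}. Put $X^{\tr}=X\setminus X^{\alg}$. We write $X(k,H)$ for the set of points of $X$ whose coordinates are algebraic numbers of degree at most $k$ and absolute multiplicative Weil height at most $H$.

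\begin{definition*}
A family $(X_t)$ of subsets of $K^n$ \emph{satisfies the counting bound} if for all $k\geq1$ and $\varepsilon>0$ there is $C$ such that
\[
\#X_t^{\tr}(k,H)\leq CH^{\varepsilon}\qquad\text{for all $t$ and all $H\geq 1$.}
\]
\end{definition*}

\begin{customthm}{(A)}
In a $P$-minimal expansion of a finite extension of $\QQ_p$, every definable family satisfies the counting bound.
\end{customthm}

We first explain what stood in the way. The proof in \cite{PW} combines the determinant method of Bombieri and Pila \cite{BP} with a parametrization of definable sets by finitely many maps with bounded derivatives. Cluckers, Comte and Loeser \cite{CCL} carried this out for $p$-adic subanalytic sets, and \cite{CFL} made it uniform in $p$. Cluckers, Halupczok, Rideau-Kikuchi and Vermeulen \cite{CHRV} treated curves in Hensel minimal structures; see \cite{Clu} for a recent survey of that setting. These $p$-adic parametrizations are built from cells with definable centers, on which functions are prepared.

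Hensel minimality is not expected to follow from $P$-minimality \cite{Jo}, and the situation for preparation is as follows. Cubides Kovacsics and Delon \cite{CD} showed that $P$-minimal fields are definably complete and polynomially bounded. Using work of Darni\`ere and Halupczok \cite{DH}, they deduced that classical cell preparation holds exactly when there are definable Skolem functions. Such functions need not exist \cite{CN}, and \cite{CD} ends by asking what can be done without them. We do not give a preparation theorem here. We show instead that counting does not need one.

In fact it needs very little of minimality. Recall that a structure is \emph{NIP} if no definable family contains, for every $k$, some $k$ sets all of whose $2^k$ Boolean combinations are non-empty. O-minimal and $P$-minimal structures are NIP.

\begin{customthm}{(B)}
In an NIP expansion of the field $\RR$ or $\QQ_p$, every definable family of locally closed sets satisfies the counting bound.
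\end{customthm}

An o-minimal family is a finite union of families of locally closed sets. So Theorem (B) contains the theorem of \cite{PW} and its extension to points of bounded degree \cite{Pi}. It also applies to structures which define infinite discrete sets, such as $(\RR,2^{\ZZ})$ \cite{GH} and $(\QQ_p,p^{\ZZ})$ \cite{Ma}. Counting theorems beyond o-minimality were known for certain oscillating curves \cite{CM} and, with a different algebraic part, for certain expansions by a dense set \cite{El}. Neither hypothesis of Theorem (B) can be omitted (Remark \ref{rem:sharp}).

Both theorems come from the following statement, where $I=\{x\in K:|x|\leq1\}$.

\begin{customthm}{(C)}
In a structure as in Theorem (A) or (B), let $(X_t)$ be a definable family of compact nowhere dense subsets of $I^n$, and let $\varepsilon>0$. There are $d$ and $C$ such that every $X_t(1,H)$ lies on at most $CH^\varepsilon$ hypersurfaces of degree at most $d$.
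\end{customthm}

What replaces parametrization is a covering theorem. A \emph{box} in $K^D$ is a set $gI^D$ with $g\in\mathrm{GL}_D(K)$, and its \emph{volume} is $|\det g|$.

\begin{customthm}{(D)}
Let $m\geq0$, $\rho\geq1$ and $D\geq2(\rho+1)^m$ be integers, and let $s>2(m+1)/(\rho D)$. In a structure as in Theorem (A) or (B), let $(Y_t)$ be a definable family of compact subsets of $I^D$ whose images under all linear maps $K^D\to K^{m+1}$ are nowhere dense. There is $C$ such that, for $0<\delta\leq1$, every $Y_t$ is covered by at most $C\delta^{-s}$ boxes of volume at most $\delta$.
\end{customthm}

The idea is that boxes can be rescaled. It therefore suffices to cover each rescaled set \emph{once}, by boxes with $\sum\vol^s<1$, and to iterate. By compactness one may do this for a single Hausdorff limit, with no uniformity at all. Boxes of very different sizes are allowed, so singular points can be handled by induction on the dimension. Only generic polynomial approximation is left to prove, and we derive it from NIP.

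Several ingredients have precedents. Rescaling and iterating is the mechanism of Yomdin's work \cite{Yo}. The study of Hausdorff limits through externally definable sets follows Walsberg \cite{Wa}. Section \ref{ss:por} is in the spirit of \cite{SiVC,HW,Wa}. Lemma \ref{lem:zero} uses the ratio set argument of \cite{FHM}, and over $\RR$ it is close to results of Hieronymi and Miller \cite{HMi}. Signs of finite differences were used to prove real smoothness in \cite{LS,HW}, and generic differentiability in $P$-minimal fields is due to \cite{KL,Jo}. We prove the versions that we need. The passage from Theorem (C) to the counting bound follows \cite{PW,Pi}.

Section \ref{sec:prelim} fixes notation and a class of structures which is closed under Hausdorff limits. Section \ref{sec:approx} establishes polynomial approximation in that class. Theorems (D), (C), (B) and (A) are proved in Section \ref{sec:count}, in this order.

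\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $K$ is $\RR$ or a finite extension of $\QQ_p$. In the $p$-adic case $\varpi$ is a uniformizer, $|\varpi|^{-1}$ is the cardinality of the residue field, and $I$ is the valuation ring $\cO_K$. We give $K^m$ the maximum norm and a Haar measure. A \emph{radius} is an element of $|K^\times|$, and a \emph{ball} is a set $B(c,\delta)=\{x:|x-c|\leq\delta\}$ with $\delta$ a radius. We let $N_\delta(A)$ be the least number of balls of radius $\delta$ needed to cover $A$. A set \emph{splits} a ball if the ball meets both the set and its complement. A polynomial has \emph{order} $\rho$ if its degree in each variable is at most $\rho$. We put $\Delta_hf(x)=f(x+h)-f(x)$.

Definable means definable with parameters. Definable families may be indexed by radii, since a radius is represented by an element of $K^\times$. The letter $C$ denotes a positive constant which may change from line to line. It may depend on the family under discussion, but never on the member or on the radius. The same applies to the threshold implicit in ``$\delta$ small enough''.

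In the $p$-adic case, fix $g\geq1$ and $u\in\cO_K$. The relation ``$\varpi^{-j}y\in u+\varpi^g\cO_K$'' between $y$ and the radius $|\varpi|^j$ is definable in the field, because the angular component maps are \cite[Lemma 1.3]{CL}.

We use the following standard facts about semialgebraic sets (see \cite{De,SvdD} for the $p$-adic case). A countable semialgebraic set is finite. The finite members of a semialgebraic family have bounded cardinality. A semialgebraic subset of $K^N\times K^n$ with finite fibers over $K^N$ is a finite union of graphs of continuous semialgebraic maps on locally closed sets.

\subsection{Admissible structures}

\begin{definition}
An expansion $(K,\cL)$ of the field $K$ is \emph{admissible} if it is NIP and, when $K$ is a proper extension of $\QQ_p$, the following holds.
\begin{itemize}
\item[(G)] For every definable family $(A_t)$ of subsets of $\cO_K$ there is $N$ such that, whenever $A_t$ contains $u,2u,\dots,Nu$ for a unit $u$, it contains $B(ju,|\varpi|^N)$ for some $1\leq j\leq N$.
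\end{itemize}
\end{definition}

Condition (G) is used only through the next remark.

\begin{remark}\label{rem:groups}
Let $(K,\cL)$ be $p$-adic and admissible, and consider a definable family of closed subgroups of $(\cO_K,+)$, each containing a unit. Then there is $g$ such that all of them contain $\varpi^g\cO_K$. This is trivial for $K=\QQ_p$ and follows from (G) otherwise.
\end{remark}

Recall that $(K,\cL)$ is \emph{$P$-minimal} if, in every model of its theory, each definable subset of the line is semialgebraic.

\begin{lemma}\label{lem:Pmin}
A $P$-minimal expansion of a finite extension of $\QQ_p$ is admissible.
\end{lemma}

\begin{proof}
It is NIP by \cite{HM}. By compactness and cell decomposition in one variable \cite{De}, there are $N_0$ and $n$ such that each $A_t$ is a union of at most $N_0$ cells. A cell is a point, or is defined by bounds on $|x-c|$ and the condition that $x-c$ lie in a given coset of the $n$-th powers. If $A_t$ contains $u,\dots,(N_0+1)u$, two of these points lie in the same cell. One of the two, say $x$, satisfies $|x-c|\geq|N_0!|$. All elements close enough to $1$ are $n$-th powers, so the cell contains a ball around $x$ whose radius depends only on $N_0$ and $n$.
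\end{proof}

\subsection{Hausdorff limits}

The closed subsets of $I^D$ form a compact space for the Hausdorff metric, with the empty set as an isolated point. Let $(K,\cL^\sharp)$ be the expansion of the field $K$ by a predicate for each limit of a sequence of members of an $\cL$-definable family of compact subsets of some $I^D$. Every $\cL$-definable compact subset of $I^D$ is $\cL^\sharp$-definable.

A subset of $M^n$ is \emph{externally definable} if it is the trace on $M^n$ of a set definable in an elementary extension of $M$. We need the following result of Shelah \cite{Sh}; see also \cite[Chapter 3]{Si}.

\begin{theorem}[Shelah]\label{thm:shelah}
If $M$ is NIP, then the expansion of $M$ by all externally definable sets is NIP, and every set definable in it is externally definable in $M$.\qed
\end{theorem}

\begin{proposition}\label{prop:sharp}
If $(K,\cL)$ is admissible, then so is $(K,\cL^\sharp)$.
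\end{proposition}

\begin{proof}
Let $K^*$ be a non-principal ultrapower of $(K,\cL)$ over $\mathbb N$. The ring of finite elements of $K^*$ and its ideal of infinitesimals are externally definable, each by an inequality $|x|<|c|$. The standard part map $\st$ identifies their quotient with $K$. If $Y_{t_j}\to Y$ and $t$ is the class of $(t_j)$, then $Y=\st(Y_t(K^*))$. So $(K,\cL^\sharp)$ is interpretable in the expansion of $K^*$ given by Theorem \ref{thm:shelah}, and it is NIP.

Moreover, if $A$ is $\cL^\sharp$-definable, then $\st^{-1}(A)$ is externally definable in $K^*$. Hence $A$ is the trace on $K$ of a set definable in an elementary extension of $(K,\cL)$. For a given formula and a given $N$, condition (G) is first order, and it passes to traces on $K$. So it holds for $\cL^\sharp$ if it holds for $\cL$.
\end{proof}

\section{Porosity and polynomial approximation}\label{sec:approx}

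In this section $(K,\cL)$ is admissible and $m\geq1$.

\subsection{Porosity}\label{ss:por}

\begin{proposition}\label{prop:por}
Let $(Z_t)$ be a definable family of closed subsets of $I^m$. There is $\gamma>0$ such that, for all $t$, every ball of radius $\delta$ in $I^m$ contains a ball of radius at least $\gamma\delta$ which is not split by $Z_t$.
\end{proposition}

\begin{proof}
After enlarging the family by rescaling, it suffices to treat the ball $I^m$. Say that $E\subseteq I^m$ is \emph{$\delta$-fine} if every ball of radius $\delta$ in $I^m$ meets the interior of $E$ and the interior of its complement. No definable family has $\delta$-fine members for arbitrarily small $\delta$. Indeed, suppose that all Boolean combinations of $E_1,\dots,E_k$ have interior. The same is then true after adding a $\delta$-fine set $E_{k+1}$ with $\delta$ small, and induction on $k$ contradicts NIP.

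\smallskip
\emph{Case 1: $K$ is $p$-adic.} Suppose that $Z_t$ splits all balls $B\subseteq I^m$ of radius $\delta$. For each of them let $\varepsilon_B$ be the largest radius such that $B\not\subseteq Z_t+B(0,\varepsilon_B)$. It exists because $Z_t$ is closed. The union of the sets $B\cap(Z_t+B(0,\varepsilon_B))$ is clopen, $\delta$-fine, and uniformly definable from $t$ and $\delta$. So $\delta$ is bounded below.

\smallskip
\emph{Case 2: $K=\RR$.} Balls are connected, so we may replace $Z_t$ by its boundary and assume that it is nowhere dense. We look for a ball disjoint from $Z_t$.

Let $m=1$. If $Z_t$ meets all balls of radius $\delta$ in $I$, then the union of the left halves of the bounded components of $\RR\setminus Z_t$ is $3\delta$-fine. Again $\delta$ is bounded below.

Now let $Z_t\subseteq I^m\times I$, and assume the result for $I$ and $I^m$. There are finitely many balls $J_1,\dots,J_N\subseteq I$ such that every nowhere dense fiber $(Z_t)_x$ misses one of them. The sets $C_j=\{x:(Z_t)_x\cap J_j\neq\emptyset\}$ are closed. By induction there is a ball $B\subseteq I^m$, of radius bounded below, which none of them splits. By Baire's theorem some $x\in B$ has a nowhere dense fiber. So some $C_j$ misses $B$, and $Z_t$ misses $B\times J_j$.
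\end{proof}

\begin{corollary}\label{cor:por}
Let $(Z_t)$ be a definable family of closed subsets of $I^m$.
\begin{enumerate}
\item There is $\theta>0$ such that the balls of radius $\delta$ in $I^m$ which are split by $Z_t$ all lie in a set of measure at most $C\delta^\theta$. In particular, if $Z_t$ is nowhere dense, it has measure zero.
\item Suppose that $Z_{t_j}\to Z$ and that, for each radius $\delta$, only finitely many $Z_{t_j}$ contain a ball of radius $\delta$. Then $Z$ is nowhere dense.
\item The union of an increasing sequence of nowhere dense members of the family is nowhere dense.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Subdivide $I^m$ into $M$ balls of equal radius, subdivide each of these in the same way, and so on. If $M$ is large, each ball of generation $i$ contains one of generation $i+1$ which lies in a ball not split by $Z_t$. In the real case we may require that its neighbors of generation $i+1$ lie there too. Discard one such ball at each stage. What remains after $i$ generations has relative measure $(1-1/M)^i$. It contains every split ball whose radius is at most that of generation $i$.

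(2) Let $B\subseteq I^m$ be a ball. For large $j$, the set $Z_{t_j}$ misses a ball in $B$ of fixed radius. Infinitely many of these balls contain a common ball, whose interior misses $Z$.

(3) The closure of the union is the limit of the sequence, so (2) applies.
\end{proof}

\subsection{Nowhere dense subsets of the line}

Although Skolem functions may be missing, one can choose points in nowhere dense compact sets.

\begin{lemma}\label{lem:choice}
Let $(A_t)$ be a definable family of non-empty compact nowhere dense subsets of $I$. There is a definable function $t\mapsto a(A_t)\in A_t$ which depends only on the set $A_t$, and does so continuously for the Hausdorff metric.
\end{lemma}

\begin{proof}
For $K=\RR$ take the minimum. Let $K$ be $p$-adic and write $A=A_t$. For a ball $B$ of radius $|\varpi|^k$ which meets $A$, and for $g\geq 1$, put $A_{B,g}=(A\cap B)+\varpi^{k+g}\cO_K$.

We claim that there is $g$, independent of $t$ and $B$, such that $A_{B,g}$ is invariant under no translation of absolute value $|\varpi|^k$. The groups of translations preserving the sets $A_{B,g}$, rescaled to lie in $\cO_K$, form a definable family. So by Remark \ref{rem:groups} there is a fixed $g_0$ such that, if $A_{B,g}$ admits such a translation, it contains a ball of radius $|\varpi|^{k+g_0}$. By Proposition \ref{prop:por}, that ball contains one of radius $|\varpi|^{k+g_0+g_1}$ disjoint from $A$, with $g_1$ fixed. This is impossible if $g\geq g_0+g_1$, which proves the claim.

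Fix such a $g$ and a linear order on the subsets of the finite ring $\cO_K/\varpi^g\cO_K$. For $x\in A\cap B$ let $\Pi(x)$ be the image of $\varpi^{-k}(A_{B,g}-x)$ in this ring. If $\Pi(x)=\Pi(x')$, then $A_{B,g}$ is invariant under translation by $x-x'$, so $|x-x'|<|\varpi|^k$. Hence the points where $\Pi$ is least lie in a single maximal proper subball $B^+$ of $B$. The map $(t,B)\mapsto B^+$ is definable, and $B^+$ meets $A$.

Let $a(A)$ be the point common to $I\supseteq I^+\supseteq I^{++}\supseteq\cdots$. It belongs to $A$. It is definable, as the only $x\in I$ with $x\in B(x,\delta)^+$ for all radii $\delta\leq1$. Finally, its class modulo $\varpi^l$ depends only on the image of $A$ modulo $\varpi^{l+g}$.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $(A_t)$ be a definable family of compact nowhere dense subsets of $I$, and let $\eta>0$. Then $N_\delta(A_t)\leq\delta^{-\eta}$ for all $t$ and all small enough $\delta$.
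\end{lemma}

\begin{proof}
Suppose first that the sets are finite. For a definable family $\mathcal A$ of finite subsets of $I$ put
\[
\sigma(\mathcal A)=\limsup_{\delta\to0}\ \sup_{A\in\mathcal A}\frac{\log N_\delta(A)}{\log(1/\delta)}\leq1.
\]
For $A\in\mathcal A$, the ratios $(a'-a)/(b-b')$ with $a,a',b,b'\in A$ and $b\neq b'$ form a finite set. By Proposition \ref{prop:por} there is $\lambda\in I$ at distance at least $\gamma$ from all of them, with $\gamma>0$ independent of $A$. Then
\[
|(a+\lambda b)-(a'+\lambda b')|\geq\gamma|b-b'|.
\]
So $(a,b)\mapsto a+\lambda b$ is bi-Lipschitz on $A^2$ with uniform constants, and $N_\delta(A)^2\leq CN_\delta(A+\lambda A)$. The sets $A+\lambda A$ with $A\in\mathcal A$ and $\lambda\in I$, scaled by a constant to fit in $I$, form a definable family $\mathcal A'$ of finite sets. We have $\sigma(\mathcal A')\geq2\sigma(\mathcal A)$. Iterating gives $\sigma(\mathcal A)=0$.

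In general it suffices to find a definable family of finite sets $A_{t,\delta}\subseteq A_t$ such that each point of $A_t$ is within $C\delta$ of $A_{t,\delta}$. In the $p$-adic case use Lemma \ref{lem:choice} to choose a point in each non-empty $A_t\cap B$, where $B$ has radius $\delta$. In the real case take the endpoints of the components of $\RR\setminus A_t$ of length at least $\delta$, and apply Proposition \ref{prop:por}.
\end{proof}

\subsection{Approximation of functions}

For a continuous function $f$ on a ball $B$ of radius $\delta$ in the $p$-adic case, put
\[
M_r(f,B)=\max\{|\Delta_{h_1}\cdots\Delta_{h_r}f(x)|:x\in B,\ |h_1|,\dots,|h_r|\leq\delta\}.
\]

\begin{lemma}\label{lem:whitney}
Let $K$ be $p$-adic and $r\geq0$. Consider a definable family of continuous functions $f\colon B\to K$ on balls $B\subseteq K^m$. If $\varepsilon$ is a radius and $M_r(f,B)\leq\varepsilon$, then $|f-P|\leq C\varepsilon$ on $B$ for some polynomial $P$ of total degree less than $r$.
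\end{lemma}

\begin{proof}
We use induction on $r$, for all families at once. For $r=0$ take $P=0$. Suppose that $M_{r+1}(f,B)\leq\varepsilon$, where $B=B(c,\delta)$. Write $\equiv$ for congruence modulo $B(0,\varepsilon)$, and put $w(h)=\Delta_{h_1}\cdots\Delta_{h_r}f(c)$ for $|h_i|\leq\delta$. Replacing $c$ by another point of $B$ does not change $w$ up to $\equiv$. So $w$ is symmetric and, up to $\equiv$, additive in each $h_i$.

If $r\geq1$, then for each $h$ the set
\[
\{\lambda\in\cO_K:w(\lambda h_1,h_2,\dots,h_r)\equiv\lambda w(h)\}
\]
is a closed subgroup containing $1$. By Remark \ref{rem:groups} it contains $p^g\cO_K$ for a fixed $g$. Thus $p^gw(\lambda h_1,h_2,\dots,h_r)\equiv p^g\lambda w(h)$ for all $\lambda\in\cO_K$.

Let $W$ be the symmetric $K$-multilinear form which agrees with $w$ on tuples from an $\cO_K$-basis of $B(0,\delta)$. Then $|w-W|\leq C\varepsilon$. The $r$-th differences of $Q(x)=W(x-c,\dots,x-c)/r!$ are given by $W$, so $M_r(f-Q,B)\leq C\varepsilon$. Now apply the induction hypothesis to the family of all $f-Q$ with $\deg Q\leq r$.
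\end{proof}

\begin{proposition}\label{prop:taylor}
Let $(f_t)$ be a definable family of continuous functions $I^m\to I$, and let $\rho\geq1$. For all $t$ and all small enough radii $\delta$, there are a ball $B\subseteq I^m$ of radius $\delta$ and a polynomial $P$ of order $\rho$ such that $|f_t-P|\leq C\delta^{\rho+1}$ on $B$.
\end{proposition}

\begin{proof}[Proof in the $p$-adic case]
Write $f=f_t$, $r=\rho+1$, $M_j(B)=M_j(f,B)$ and $w(x;h)=\Delta_{h_1}\cdots\Delta_{h_r}f(x)$. Call a ball $B\subseteq I^m$ \emph{regular} if $M_{r+1}(B)\leq|p|^rM_r(B)$.

\smallskip
\emph{Step 1:} If $B$ is regular of radius $\delta$, and $B'\subseteq B$ has radius $|p|\delta$, then $M_r(B')\leq|p|^rM_r(B)$. Indeed, up to errors of size at most $|p|^rM_r(B)$, the function $w(x;h)$ is independent of $x\in B$, and hence additive in each $h_i$. So, up to such an error, $w(x;ph_1,\dots,ph_r)$ equals $p^rw(x;h)$.

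\smallskip
\emph{Step 2:} The irregular balls of radius $\delta$ have total measure at most $C\delta^\theta$, for some $\theta>0$. Let $B$ be one of them, and write $M_r(B)=|\varpi|^{j(B)}$; note that $M_r(B)\neq0$. Let $S_B$ be the set of $h\in B(0,\delta)^r$ such that $\varpi^{-j(B)}w(x;h)$ modulo $p^r$ is independent of $x\in B$. This set is closed under addition in each $h_i$ when the other entries are fixed. Since $B$ is irregular, there is some $h\in B(0,\delta)^r$ outside $S_B$.

Choose $a\in B(0,\delta)^r$ at random. The $2^r$ tuples whose $i$-th entry is $a_i$ or $h_i-a_i$ are each uniformly distributed, and they never all lie in $S_B$. So the complement of $S_B$ has relative measure at least $2^{-r}$. By averaging, there is a single $h'$ which lies outside $S_B$ for at least a proportion $2^{-r}$ of the irregular balls $B$ of radius $\delta$.

For $u\in\cO_K/p^r\cO_K$, let $E_u$ be the union, over all irregular balls $B$ of radius $\delta$, of the sets
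\[
\{x\in B:\varpi^{-j(B)}w(x;h')\equiv u\bmod p^r\}.
\]
The $E_u$ are clopen and uniformly definable from $t$, $\delta$ and $h'$. If $h'\notin S_B$, then some $E_u$ splits $B$. Corollary \ref{cor:por}(1) now gives the bound.

\smallskip
\emph{Step 3:} The bounds of Step 2 form a convergent geometric series. So there is a radius $\delta_0$, independent of $t$, and a point $x$ such that $B(x,\delta)$ is regular for all $\delta\leq\delta_0$. By Step 1, $M_r(B(x,\delta))\leq C\delta^r$. Lemma \ref{lem:whitney} finishes the proof.
\end{proof}

\begin{proof}[Proof in the real case]
Write $f=f_t$ and $r=\rho+1$. Put $\varepsilon=\delta^N$, where $N\geq r+1$ is an integer to be fixed in Step 2. Write $\Delta_i$ for $\Delta_{\varepsilon e_i}$, where $e_1,\dots,e_m$ is the standard basis.

\smallskip
\emph{Step 1:} Apply Proposition \ref{prop:por} successively to the closed sets
\[
\{x\in[-1,0]^m:\Delta_i^jf(x)\geq0\},\qquad 1\leq i\leq m,\quad1\leq j\leq r+1.
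\]
We get a ball $Q_0$, of fixed radius $\gamma$, on which each $\Delta_i^jf$ is everywhere non-negative or everywhere negative. So for $1\leq j\leq r$, the function $|\Delta_i^jf|$ is monotone along every progression of step $\varepsilon e_i$ in $Q_0$.

Let $Q_j$ be the concentric ball of radius $\gamma(1-j/2r)$. We show by induction on $j\leq r$ that $|\Delta_i^jf|\leq C\varepsilon^j$ on $Q_j$. This is clear for $j=0$. Starting from $x\in Q_j$, we can take $L\geq1/(C\varepsilon)$ steps inside $Q_{j-1}$ in the direction in which $|\Delta_i^jf|$ does not decrease. The sum of $L$ consecutive values of $\Delta_i^jf$ is a difference of two values of $\Delta_i^{j-1}f$, and its terms have the same sign. Hence $L|\Delta_i^jf(x)|\leq C\varepsilon^{j-1}$, as required.

\smallskip
\emph{Step 2:} Let $E$ be the union of the balls of radius $\varepsilon$ in $I^m$ on which $f$ oscillates by at least $2\delta^r$. It is closed. Each of these balls is split by $\{f\leq c\}$ for some $c\in\delta^r\ZZ\cap I$. By Corollary \ref{cor:por}(1), $E$ has measure at most $C\delta^{-r}\varepsilon^\theta$, where $\theta$ depends only on the family of sublevel sets. Fix $N$ with $N\theta>r$. By Proposition \ref{prop:por}, if $\delta$ is small then $Q_r$ contains a ball of fixed radius which misses $E$. Let $B$ be the concentric ball of radius $\delta$.

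\smallskip
\emph{Step 3:} Let $G$ be the intersection of $B$ with a translate of $\varepsilon\ZZ^m$. For a sequence $(a_n)_{0\leq n\leq J}$, Newton's formula gives
\[
\Bigl|a_n-\sum_{j<r}\binom nj\Delta^ja_0\Bigr|\leq\binom nr\max|\Delta^ra|.
\]
By Step 1, on each line of $G$ parallel to an axis, $f$ is therefore within $C(\delta/\varepsilon)^r\varepsilon^r=C\delta^r$ of a polynomial of degree less than $r$.

Let $L_i$ be Lagrange interpolation in the $i$-th variable at $r$ grid values with mutual distances at least $\delta/r$. These operators have bounded norm on $B$, so $|f-L_if|\leq C\delta^r$ on $G$. The polynomial $P=L_1\cdots L_mf$ has order $\rho$. Since
\[
f-P=\sum_iL_1\cdots L_{i-1}(f-L_if),
\]
we have $|f-P|\leq C\delta^r$ on $G$.

Every point of $B$ is within $\varepsilon$ of a point of $G$. Between these two points $f$ varies by less than $2\delta^r$, by Step 2. The polynomial $P$ is bounded by $C$ on $B$, so it varies by at most $C\varepsilon/\delta\leq C\delta^r$.
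\end{proof}

\subsection{Approximation of sets}

A nowhere dense definable set may have infinitely many sheets, and its fibers may be infinite. Nevertheless, outside a small set, few polynomials approximate all its sheets. For a radius $\delta$, let $\delta'$ be the largest radius which is at most $\delta/4$.

\begin{proposition}\label{prop:sets}
Let $Y\subseteq I^m\times I$ be compact, definable and nowhere dense, and let $\rho\geq1$. There is a definable family $(Z_\delta)$ of closed subsets of $I^m$ with the following properties.
\begin{enumerate}
\item For each radius $\gamma$, if $\delta$ is small enough then $Z_\delta$ contains no ball of radius $\gamma$.
\item For each $\eta>0$, the following holds if $\delta$ is small enough. For every ball $B'\subseteq I^m$ of radius $\delta'$ there are at most $\delta^{-\eta}$ polynomials of order $\rho$ such that each $(x,y)\in Y$ with $x\in B'\setminus Z_\delta$ satisfies $|y-P(x)|\leq C\delta^\rho$ for one of them.
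\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{$\delta$-strip} is a pair $(B,P)$, where $B=B(c,\delta)\subseteq I^m$ and $P$ has order $\rho$, such that for every $x\in B$ there is $y\in Y_x$ with $|y-P(x)|<\delta^\rho$. Its \emph{core} is the open set
\[
\{(x,y):|x-c|<\delta/2,\ |y-P(x)|<\delta^\rho\}.
\]
Let $Y^\delta$ be the compact set obtained by removing from $Y$ the cores of all $\delta$-strips. Let $Z_\delta$ be its projection to $I^m$. Both are uniformly definable in $\delta$.

For a radius $\varepsilon$, the set of $x$ such that $Y_x$ contains a ball of radius $\varepsilon$ is closed. It is nowhere dense, because it lies in a finite union of closed sets of the form $\{x:J\subseteq Y_x\}$ with $J$ a ball. By Corollary \ref{cor:por}(3), $Y_x$ is nowhere dense for all $x$ in a dense open set $\Omega\subseteq I^m$.

\smallskip
\emph{Proof of (1).} Suppose not. Then there is a ball $U\subseteq\Omega$ such that $U\subseteq Z_\delta$ for arbitrarily small $\delta$. For all $\delta$ with $U\subseteq Z_\delta$, use Lemma \ref{lem:choice} to define $f_\delta(x)=a(Y^\delta_x)$ on $U$.

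Since $Y^\delta$ is compact, $x\mapsto Y^\delta_x$ is upper semicontinuous. It is continuous outside the boundaries of the closed sets $\{x:Y^\delta_x\cap J\neq\emptyset\}$, where $J$ ranges over a countable family of balls whose interiors form a basis. So $f_\delta$ has a dense set of points of continuity. The points where its oscillation is at least $\varepsilon$ therefore form a closed nowhere dense set. By Corollary \ref{cor:por}(3), the closure of the set of discontinuities of $f_\delta$ is nowhere dense. By Proposition \ref{prop:por}, $f_\delta$ is continuous on some ball in $U$ whose radius is independent of $\delta$.

Apply Proposition \ref{prop:taylor} to the family of all continuous restrictions of the $f_\delta$ to balls of this radius, rescaled to $I^m$. For small $\delta$ we obtain $B=B(c,\delta)\subseteq U$ and $P$ of order $\rho$ with $|f_\delta-P|\leq C\delta^{\rho+1}<\delta^\rho$ on $B$. Then $(B,P)$ is a $\delta$-strip whose core contains $(c,f_\delta(c))$. This point belongs to $Y^\delta$, a contradiction.

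\smallskip
\emph{Proof of (2).} Each point of $Y$ over $B'\setminus Z_\delta$ lies in the core of a $\delta$-strip $(B,P)$, and then $B'\subseteq B$. Choose a grid
\[
G=c+\lambda\{0,\dots,\rho\}^m\subseteq B'\cap\Omega,\qquad|\lambda|\geq\delta/C.
\]
This is possible since $\Omega$ is dense and open. By Lagrange interpolation, a polynomial of order $\rho$ is bounded on $B'$ by $C$ times its maximum on $G$.

For each $x\in G$, the values $P(x)$ coming from $\delta$-strips with $B'\subseteq B$ are within $\delta^\rho$ of $Y_x$. By Lemma \ref{lem:zero} they lie in at most $\delta^{-\eta/\#G}$ balls of radius $\delta^\rho$, once $\delta$ is small. So these polynomials fall into at most $\delta^{-\eta}$ classes, and two in the same class differ by at most $C\delta^\rho$ on $B'$. Choose one from each class.
\end{proof}

\section{Coverings and rational points}\label{sec:count}

\subsection{Coverings by boxes}

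The next proposition concerns a single set and asserts no uniformity.

\begin{proposition}\label{prop:onestep}
Let $m,\rho,D,s$ be as in Theorem (D), and let $(K,\cL)$ be admissible. Let $Y\subseteq I^D$ be a compact definable set whose coordinate projections to $I^{m+1}$ are all nowhere dense. For each $\varepsilon>0$, the set $Y$ is covered by the interiors of finitely many boxes $\Lambda_i$ with $\sum_i\vol(\Lambda_i)^s<\varepsilon$.
\end{proposition}

\begin{proof}
We begin with an observation. Let $W\subseteq K^D$ be a linear subspace of dimension at most $D/2$. The points of $I^D$ within $C\delta^\rho$ of $W$ lie in the interior of a box of volume at most $C\delta^{\rho D/2}$, where the two constants may differ. To see this, use a basis adapted to $W$: an orthonormal basis in the real case, and a basis of $\cO_K^D$ in the $p$-adic case.

We argue by induction on $m$, for all admissible structures at once. The conditions on $\rho$, $D$ and $s$ persist when $m$ decreases.

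If $m=0$, Lemma \ref{lem:zero} gives $N_{\delta^\rho}(Y)\leq\delta^{-1}$ for small $\delta$. Each ball of radius $\delta^\rho$ is within $\delta^\rho$ of a line through the origin. The observation gives a covering with $\sum\vol^s\leq C\delta^{s\rho D/2-1}$, which tends to $0$.

Let $m\geq1$. For each coordinate projection $\pi\colon I^D\to I^m$ and each remaining coordinate $y_i$, apply Proposition \ref{prop:sets} to the image of $Y$ under $(\pi,y_i)$. This gives a family $Z^{\pi,i}_\delta$. Choose $\delta_j\to0$ such that each sequence $Z^{\pi,i}_{\delta_j}$ converges, say to $Z^{\pi,i}$. These limits are $\cL^\sharp$-definable, and they are nowhere dense by Corollary \ref{cor:por}(2). Put
\[
Y'=Y\cap\bigcap_\pi\pi^{-1}\Bigl(\bigcup_iZ^{\pi,i}\Bigr).
\]
This set is compact and $\cL^\sharp$-definable, and its coordinate projections to $I^m$ are nowhere dense. By Proposition \ref{prop:sharp} and induction, it is covered by the interiors of finitely many boxes with $\sum\vol^s<\varepsilon/2$.

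Let $Y''$ be the compact part of $Y$ outside these interiors. Suppose that $\delta=\delta_j$ with $j$ large. Then every $y\in Y''$ satisfies $\pi(y)\notin\bigcup_iZ^{\pi,i}_\delta$ for some $\pi$. Otherwise a limit of counterexamples would lie in $Y'\cap Y''$.

Cover $I^m$ by $C\delta^{-m}$ balls of radius $\delta'$. For each $\pi$ and each of these balls, use Proposition \ref{prop:sets}(2) with $\eta=1/D$ in every remaining coordinate. Thus $Y''$ is a union of at most $C\delta^{-m-1}$ pieces, on each of which
\[
|y-P(\pi(y))|\leq C\delta^\rho
\]
for some $\pi$ and some polynomial map $P\colon K^m\to K^D$ of order $\rho$. The image of $P$ lies in the span of its coefficient vectors, which has dimension at most $(\rho+1)^m\leq D/2$. By the observation, $Y''$ is covered by the interiors of boxes with $\sum\vol^s\leq C\delta^{s\rho D/2-m-1}$. This is less than $\varepsilon/2$ for large $j$.
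\end{proof}

By Lemma \ref{lem:Pmin}, the structures in Theorems (A) and (B) are admissible. From now on $(K,\cL)$ is any admissible structure.

\begin{proof}[Proof of Theorem (D)]
Consider the definable family
\[
\mathcal Y=\{I^D\cap g^{-1}Y_t:g\in\mathrm{GL}_D(K),\ t\text{ arbitrary}\}.
\]
The coordinate projections of its members to $I^{m+1}$ are nowhere dense. Let $Y$ belong to the Hausdorff closure $\overline{\mathcal Y}$. Then $Y$ is $\cL^\sharp$-definable. Its projections are limits of projections, so they are nowhere dense by Corollary \ref{cor:por}(2).

By Proposition \ref{prop:onestep}, applied in $(K,\cL^\sharp)$, the set $Y$ is covered by the interiors of finitely many boxes with $\sum\vol^s<2^{-s}$. The same boxes cover all sets close enough to $Y$. Since $\overline{\mathcal Y}$ is compact, finitely many such coverings serve for all of $\mathcal Y$. Let $\kappa>0$ be the least volume occurring in them.

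Now let $\Lambda=gI^D$ be any box, and apply $g$ to the covering of $I^D\cap g^{-1}Y_t$. We find that $Y_t\cap\Lambda$ is covered by finitely many boxes $\Lambda_i$ with
\[
\kappa\vol(\Lambda)\leq\vol(\Lambda_i)\leq\tfrac12\vol(\Lambda),\qquad\sum_i\vol(\Lambda_i)^s\leq\vol(\Lambda)^s.
\]
Start with $I^D$, and repeatedly replace each box of volume greater than $\delta$ in this way. The process stops, because volumes are at least halved. At every stage the boxes cover $Y_t$ and satisfy $\sum\vol^s\leq1$. The final boxes have volumes between $\kappa\delta$ and $\delta$, so there are at most $(\kappa\delta)^{-s}$ of them.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem (C)]
For $d\geq1$ let $D=\binom{n+d}{n}$. Let $\varphi\colon I^n\to I^D$ be given by the monomials of degree at most $d$, and put $Y_t=\varphi(X_t)$. The set $X_t$ has measure zero by Corollary \ref{cor:por}(1). A linear image of $Y_t$ in $K^n$ is the image of $X_t$ under a polynomial map $K^n\to K^n$. So it is compact of measure zero, and hence nowhere dense.

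Put $m=n-1$. If $n\geq2$, let $\rho$ be maximal with $2(\rho+1)^m\leq D$. For large $d$ it has the order of magnitude of $d^{n/(n-1)}$. If $n=1$, let $\rho=d^2$. In both cases $d/\rho\to0$ as $d\to\infty$. Theorem (D) applies with $s=3n/(\rho D)$.

Take $x_1,\dots,x_D\in X_t(1,H)$ and let $\Theta=\det(\varphi(x_1),\dots,\varphi(x_D))$. Multiply the $j$-th column by the $d$-th power of the product of the denominators of $x_j$. This turns $\Theta$ into an integer of archimedean size at most $D!H^{ndD}$. So
\[
\Theta=0\quad\text{or}\quad|\Theta|\geq(D!H^{ndD})^{-c},
\]
where $c=1$ for $K=\RR$ and $c=[K:\QQ_p]$ otherwise. On the other hand, if all the $\varphi(x_j)$ lie in a box $\Lambda$, then $|\Theta|\leq D!\vol(\Lambda)$.

Apply Theorem (D) with $\delta=(2D!)^{-1}(D!H^{ndD})^{-c}$. In each box, the images of the points of $X_t(1,H)$ span a proper subspace of $K^D$. So these points lie on one hypersurface of degree at most $d$. The number of boxes is at most
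\[
C\delta^{-s}\leq CH^{cndDs}=CH^{3cn^2d/\rho},
\]
and the exponent is less than $\varepsilon$ when $d$ is large.
\end{proof}

For $X,S\subseteq K^n$, let $\Int_S(X)$ be the interior of $X\cap S$ in $S$. Note that $\Int_S(X)=X\cap S$ if $S$ is finite.

\begin{proposition}\label{prop:blocks}
Let $(X_t)$ be a definable family of locally closed subsets of $K^n$, and let $\varepsilon>0$. There is a semialgebraic family $\mathcal S$ such that every $X_t(1,H)$ is covered by at most $CH^\varepsilon$ sets $\Int_S(X_t)$ with $S\in\mathcal S$.
\end{proposition}

\begin{proof}
Split $K^n$ into $2^n$ closed pieces according to whether $|x_i|\leq1$ or $|x_i|\geq1$, and invert the large coordinates. This preserves heights, semialgebraic families and local closedness. So we may assume that $X_t\subseteq I^n$. As $X_t$ is open in its closure, we have $X_t\cap\Int_S(\cl X_t)=\Int_S(X_t)$. So we may also assume that $X_t$ is compact.

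We prove the following by induction on $m\leq n$; the proposition is the case $m=n$.
\begin{quote}
For all $d$ and $\varepsilon$ there are $d'$ and $C$ with the following property. Let $V\subseteq K^n$ be an algebraic set of Zariski dimension at most $m$, defined in degree at most $d$. Then $(X_t\cap V)(1,H)$ is covered by at most $CH^\varepsilon$ sets $\Int_S(X_t)$, with $S$ an algebraic set defined in degree at most $d'$.
\end{quote}
If $m=0$, take $S=V$. Let $m\geq1$. The sets $X'=(X_t\cap V)\setminus\Int_V(X_t)$ are compact and belong to a definable family.

We claim that each coordinate projection $\pi(X')\subseteq I^m$ is nowhere dense. Over a Zariski dense open subset of affine $m$-space, the Zariski closure of $V$ is finite \'etale, possibly empty. So if $\pi(X')$ had interior, it would contain a non-empty open set $U$ over which $V$ is a finite disjoint union of graphs of continuous maps. Each graph is open in $V$. The projections of the parts of $X'$ on these graphs are closed in $U$ and cover it, so one of them has interior. Then $X'$ contains a non-empty open subset of $V$, contrary to its definition.

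By Theorem (C), for each $\pi$ the set $\pi(X')(1,H)$ lies on at most $CH^{\varepsilon'}$ hypersurfaces of bounded degree, where $\varepsilon'=\varepsilon/(2\binom nm)$. Choose one hypersurface for each $\pi$ and intersect their preimages. Any $m$ coordinates are algebraically dependent on the intersection, so it has dimension at most $m-1$. Thus $X'(1,H)$ lies on at most $CH^{\varepsilon/2}$ algebraic sets of dimension at most $m-1$, defined in bounded degree. Apply the induction hypothesis to each of them with $\varepsilon/2$, and add the set $\Int_V(X_t)$.
\end{proof}

We now prove Theorem (B), in the slightly more general form needed for Theorem (A).

\begin{theorem}\label{thm:main}
In an admissible structure, every definable family $(X_t)$ of locally closed sets satisfies the counting bound.
\end{theorem}

\begin{proof}
Fix degrees $k_1,\dots,k_n\leq k$, and let $N=k_1+\dots+k_n$. Regard $a\in K^N$ as a tuple of monic polynomials of these degrees. The set of $(a,x)$ such that each $x_i$ is a root of the $i$-th polynomial is a finite union of graphs of continuous semialgebraic maps $\xi\colon T\to K^n$, with $T$ locally closed.

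Suppose that $x\in X_t(k,H)$ has coordinates of these degrees. The coefficients of their monic minimal polynomials are rational numbers of height at most $H'=(2H)^k$. So $x=\xi(a)$ for one of the maps $\xi$ and some $a\in\widetilde X_t(1,H')$, where $\widetilde X_t=\xi^{-1}(X_t)$. The sets $\widetilde X_t$ are locally closed. By Proposition \ref{prop:blocks}, $\widetilde X_t(1,H')$ is covered by at most $CH^\varepsilon$ sets $\Int_S(\widetilde X_t)$, with $S$ in a fixed semialgebraic family. We may assume that $S\subseteq T$.

Let $a\in\Int_S(\widetilde X_t)$. If $\xi|_S$ is not constant near $a$, then $\xi(a)$ is non-isolated in the image of a small semialgebraic neighborhood of $a$ in $S$. This image is contained in $X_t$, so $\xi(a)\in X_t^{\alg}$. The values of $\xi|_S$ at the points where it is locally constant form a countable semialgebraic set. This set is therefore finite, and its cardinality is bounded independently of $S$. So each $S$ accounts for boundedly many points of $X_t^{\tr}$. Summing over the finitely many choices of degrees and of $\xi$ gives the result.
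\end{proof}

\begin{proof}[Proof of Theorem (A)]
Write $\partial X=\cl(X)\setminus X$. In a $P$-minimal field, $\dim\partial X<\dim X$ for every non-empty definable set $X$ \cite{CDL}. Put $X_t^0=X_t$ and $X_t^{i+1}=X_t^i\cap\cl(\partial X_t^i)$. The dimensions drop, so $X_t^{n+1}=\emptyset$. Hence $X_t$ is the union of the $n+1$ sets
\[
X_t^i\setminus X_t^{i+1}=\cl(X_t^i)\setminus\cl(\partial X_t^i),
\]
which are locally closed and uniformly definable. A point of $X_t^{\tr}$ is outside the algebraic part of every subset of $X_t$. So Lemma \ref{lem:Pmin} and Theorem \ref{thm:main} give the result.
\end{proof}

\begin{remark}\label{rem:sharp}
The hypotheses of Theorem (B) are needed.
\begin{enumerate}
\item The real field with a predicate for the real algebraic numbers is NIP \cite{GH}. That predicate contains $\QQ$ and has empty algebraic part. So local closedness cannot be dropped.
\item The set of $p$-adic integers whose digits in odd positions vanish is compact and nowhere dense, so its algebraic part is empty. It contains at least $H^{1/2}/C$ integers of height at most $H$. So NIP cannot be dropped.
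\item Let $K$ be a proper finite extension of $\QQ_p$. The pair $(K,\QQ_p)$ is interpretable in $\QQ_p$, hence NIP. The closed set $\QQ_p\subseteq K$ has empty algebraic part. So some condition like (G) is needed over $K$.
\end{enumerate}
\end{remark}

We close with a question. An expansion of the real field which defines $\ZZ$ defines every closed set, so the counting bound fails in it. Does Theorem (B) remain true for all expansions of $\RR$ or $\QQ_p$ which do not define $\ZZ$? We used NIP only in Propositions \ref{prop:sharp} and \ref{prop:por}.

\begin{thebibliography}{99}

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem{Clu} R. Cluckers, \emph{From cell decomposition to motivic integration, Hensel minimality, and point counting}, arXiv:2610.09852.

\bibitem{CCL} R. Cluckers, G. Comte and F. Loeser, \emph{Non-archimedean Yomdin--Gromov parametrizations and points of bounded height}, Forum Math. Pi 3 (2015).

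\bibitem{CFL} R. Cluckers, A. Forey and F. Loeser, \emph{Uniform Yomdin--Gromov parametrizations and points of bounded height in valued fields}, Algebra Number Theory 14 (2020).

\bibitem{CHRV} R. Cluckers, I. Halupczok, S. Rideau-Kikuchi and F. Vermeulen, \emph{Hensel minimality II: Mixed characteristic and a diophantine application}, Forum Math. Sigma 11 (2023).

\bibitem{CL} R. Cluckers and E. Leenknegt, \emph{A version of $p$-adic minimality}, J. Symb. Log. 77 (2012).

\bibitem{CM} G. Comte and C. Miller, \emph{Points of bounded height on oscillatory sets}, Q. J. Math. 68 (2017).

\bibitem{CDL} P. Cubides Kovacsics, L. Darni\`ere and E. Leenknegt, \emph{Topological cell decomposition and dimension theory in $P$-minimal fields}, J. Symb. Log. 82 (2017).

\bibitem{CD} P. Cubides Kovacsics and F. Delon, \emph{Definable completeness of $P$-minimal fields and applications}, arXiv:2007.07521.

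\bibitem{CN} P. Cubides Kovacsics and K. H. Nguyen, \emph{A $P$-minimal structure without definable Skolem functions}, J. Symb. Log. 82 (2017).

\bibitem{DH} L. Darni\`ere and I. Halupczok, \emph{Cell decomposition and classification of definable sets in $p$-optimal fields}, J. Symb. Log. 82 (2017).

\bibitem{De} J. Denef, \emph{$p$-adic semi-algebraic sets and cell decomposition}, J. Reine Angew. Math. 369 (1986).

\bibitem{El} P. Eleftheriou, \emph{Counting algebraic points in expansions of o-minimal structures by a dense set}, Q. J. Math. 72 (2021).

\bibitem{FHM} A. Fornasiero, P. Hieronymi and C. Miller, \emph{A dichotomy for expansions of the real field}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem{GH} A. G\"unayd{\i}n and P. Hieronymi, \emph{Dependent pairs}, J. Symb. Log. 76 (2011).

\bibitem{HM} D. Haskell and D. Macpherson, \emph{A version of o-minimality for the $p$-adics}, J. Symb. Log. 62 (1997).

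\bibitem{HMi} P. Hieronymi and C. Miller, \emph{Metric dimensions and tameness in expansions of the real field}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{HW} P. Hieronymi and E. Walsberg, \emph{A tetrachotomy for expansions of the real ordered additive group}, Selecta Math. 27 (2021).

\bibitem{Jo} W. Johnson, \emph{Generic differentiability and $P$-minimal groups}, arXiv:2404.17234.

\bibitem{KL} T. Kuijpers and E. Leenknegt, \emph{Differentiation in $P$-minimal structures and a $p$-adic local monotonicity theorem}, J. Symb. Log. 79 (2014).

\bibitem{LS} M. C. Laskowski and C. Steinhorn, \emph{On o-minimal expansions of Archimedean ordered groups}, J. Symb. Log. 60 (1995).

\bibitem{Ma} N. Mariaule, \emph{The field of $p$-adic numbers with a predicate for the powers of an integer}, J. Symb. Log. 82 (2017).

\bibitem{Pi} J. Pila, \emph{On the algebraic points of a definable set}, Selecta Math. 15 (2009).

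\bibitem{PW} J. Pila and A. J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).

\bibitem{SvdD} P. Scowcroft and L. van den Dries, \emph{On the structure of semialgebraic sets over $p$-adic fields}, J. Symb. Log. 53 (1988).

\bibitem{Sh} S. Shelah, \emph{Dependent first order theories, continued}, Israel J. Math. 173 (2009).

\bibitem{Si} P. Simon, \emph{A guide to NIP theories}, Lecture Notes in Logic 44, Cambridge University Press, 2015.

\bibitem{SiVC} P. Simon, \emph{VC-sets and generic compact domination}, Israel J. Math. 218 (2017).

\bibitem{Wa} E. Walsberg, \emph{Externally definable quotients and NIP expansions of the real ordered additive group}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
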